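\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{slem}{Sublemma}
\theoremstyle{definition}
\newtheorem*{clm}{Claim}
\theoremstyle{remark}
\newtheorem*{rk}{Remark}

\newcommand{\vp}{\varepsilon}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{The best constant for completely bounded maps into $(C,R)_\theta$,
and a completely isometric embedding of $OH$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pisier showed that for every complete contraction $u$ from a $C^*$-algebra into
$(C,R)_\theta$ there are states $f_0,f_1$ such that
\[
\|ua\|\le K f_0(a^*a)^{(1-\theta)/2}f_1(aa^*)^{\theta/2},
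\]
with $K=c(\theta)=\theta^{-\theta}(1-\theta)^{\theta-1}$. For $OH$, that is for
$\theta=1/2$, the work of Haagerup and Musat lowers the constant from $2$ to
$\sqrt2$. We prove that the best constant for $OH$ is $3\pi/8$. For every
$0<\theta<1$ we express the best constant through an explicit convex variational
problem for two scalar functions. It never exceeds
$\min\{3\pi/8,c(\theta)^{1/2}\}$. For maps defined only on a $1$-exact operator
space, on the other hand, $c(\theta)$ is optimal. The main tool is a variational
formula for the determinant of a circular element with matrix coefficients. In the
appendix we use it to show that $OH$ embeds completely isometrically into the predual
of a von Neumann algebra, which answers a question left open by Pisier and by
Haagerup and Musat. More generally, for $1\le p\le2$, the space $(C,R)_\theta$ embeds
completely isometrically into a non-commutative $L_p$-space if and only if
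$1-1/p\le\theta\le1/p$.
\end{abstract}

\section*{Introduction}

A closed subspace $E$ of $B(H)$ inherits a norm on each matrix space $M_d(E)$, and
with these norms it is called an operator space. Many different operator spaces have
$\ell_2$ as their underlying Banach space. The simplest are the column space
$C=\overline{\rm span}[e_{k1}]$ and the row space $R=\overline{\rm span}[e_{1k}]$ in
$B(\ell_2)$. Complex interpolation joins them by the scale $R[\theta]=(C,R)_\theta$,
whose midpoint is Pisier's self-dual space $OH$ \cite{P1}.

In Banach space theory, Gaussian variables give two sharp results about Hilbert space.
They embed $\ell_2$ isometrically into $L_1$, and they determine the best constant in
the little Grothendieck theorem on maps from $L_\infty$ to $\ell_2$. Both results have
operator space versions, but the sharp forms have been missing.

The little Grothendieck theorem for maps into $OH$ is due to Pisier and Shlyakhtenko
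\cite{PS}. Pisier \cite{P4} extended it to maps from a $C^*$-algebra into
$R[\theta]$, with the constant
\[
c(\theta)=\theta^{-\theta}(1-\theta)^{\theta-1},
\]
and Xu \cite{X2} treated maps on non-commutative $L_p$-spaces. Haagerup and Musat's
solution of the Effros--Ruan conjecture \cite{HM2} replaces $c(1/2)=2$ by $\sqrt2$.
To our knowledge these are the best constants obtained so far.

As for the embedding, Junge \cite{J} proved that $OH$ is completely isomorphic to a
subspace of a von Neumann algebra predual $M_*$. The algebra $M$ cannot be semifinite
\cite{P5}. The isomorphism constant was brought down to $2$ in \cite{P4}, and to
$\sqrt2$, with $M$ hyperfinite, in \cite{HM1}. Both papers leave open whether a
completely isometric embedding exists. Completely isomorphic embeddings of
$R[\theta]$ into non-commutative $L_p$, for $1-1/p<\theta<1/p$, are given in
\cite{X1}.

We settle both problems. Theorem \ref{main} gives the best constant in Pisier's
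theorem for every $\theta$. It equals $3\pi/8=1.178\ldots$ for $OH$. For other
$\theta$ we obtain a variational formula and explicit estimates, but no closed form.
The proof shows that one map is extremal, namely the projection onto the span of a
free circular system, and then computes its completely bounded norm. Theorem
\ref{exact} shows that the improvement really uses the algebra structure of the
domain. The completely isometric embedding is Theorem \ref{embed} in the appendix.

Several ingredients come from earlier work. The use of Shlyakhtenko's generalized
circular systems \cite{S} together with the weak expectation property is taken from
\cite{PS,P4}. Applying a non-linear function to a Gaussian sum and retaining its
linear part is a classical device for Grothendieck inequalities. Bandeira, Kennedy
and Singer \cite{BKS} used it for an optimization problem over the unitary group,
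where the number $8/(3\pi)$ already appears. Sources for the determinant formula are
given before Lemma \ref{det}.

We refer to \cite{P3} for operator spaces and to \cite{VDN} for free probability. We
write $\Tr$ for the unnormalized trace on $M_d$, and $(e_k)$ for the canonical basis
of $R[\theta]$. The $n$-dimensional column and row spaces are $C_n$ and $R_n$. A
\emph{density} is a positive definite matrix of trace $1$. A $C^*$-algebra $B$ has
the weak expectation property (WEP) when $B\to B^{**}$ is a composition of complete
contractions through some $B(H)$. This property passes to $M_d(B)$. We shall often
use the identity
\begin{equation}\label{int}
\int_0^\infty\log(1+xy^{-\nu})\,dy=\frac{\pi\,x^{1/\nu}}{\sin(\pi/\nu)}
\qquad(x\ge0,\ \nu>1).
\end{equation}

\section*{Main Results}

Fix $0<\theta<1$. By definition $M_d(R[\theta])=(M_d(C),M_d(R))_\theta$. By
\cite[\S8]{P1} (see also \cite{P4}), for $y_k\in M_d$ we have
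\begin{equation}\label{norm}
\Big\|\sum y_k\otimes e_k\Big\|_{M_d(R[\theta])}^2
=\sup_{s,t}\sum\|s^{\theta/2}y_kt^{(1-\theta)/2}\|_2^2,
\end{equation}
where $s,t$ run over the densities.

Let $u\colon A\to R[\theta]$ be a linear map on a $C^*$-algebra. We are interested in
the constants $K$ for which there are states $f_0,f_1$ on $A$ such that
\begin{equation}\label{fact}
\forall a\in A\qquad\|ua\|\le Kf_0(a^*a)^{(1-\theta)/2}f_1(aa^*)^{\theta/2}.
\end{equation}
By \cite[Theorem 1 and Proposition 3]{P4}, the least such $K$ lies between
$\|u\|_{cb}$ and $c(\theta)\|u\|_{cb}$.

Put $\psi(x)=x-1-\log x$ for $x>0$. Note that $\psi\ge0$. Let $\cl G$ be the set of
non-decreasing functions from $(0,\infty)$ to $(0,1]$. For $g,h\in\cl G$ and $\rho>0$
let
\[
\Psi(g)=\int_0^\infty\psi(g(y))\,dy,\qquad
D_\rho(g,h)=\int_0^\infty g(y)h(y/\rho)\,\frac{dy}{y^2},
\]
\[
J_\rho(g,h)=\Psi(g)+\Psi(h)+\rho^\theta D_\rho(g,h).
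\]
Each $J_\rho$ is a convex function of $(\log g,\log h)$ with values in $[0,\infty]$.
We define $K(\theta)$ by
\[
\frac1{K(\theta)}=\frac1\pi\,\inf_{g,h\in\cl G}\ \sup_{\rho>0}\ J_\rho(g,h).
\]

\begin{thm}\label{main}
Let $0<\theta<1$.
\begin{itemize}
\item[\rm(i)] For every $C^*$-algebra $A$ and every complete contraction
$u\colon A\to R[\theta]$, there are states $f_0,f_1$ satisfying \eqref{fact} with
$K=K(\theta)$.
\item[\rm(ii)] There are a $C^*$-algebra $A$ and a complete contraction
$u\colon A\to R[\theta]$ for which no smaller constant is possible.
\item[\rm(iii)] We have $K(1/2)=3\pi/8$ and
$K(\theta)=K(1-\theta)\le\min\{3\pi/8,c(\theta)^{1/2}\}$. Moreover
$K(\theta)=1+\frac\theta2\log\frac1\theta+O(\theta)$ as $\theta\to0$.
\end{itemize}
\end{thm}

We first describe the extremal map. Given a countable set $\Gamma$, consider the full
Fock space, with vacuum $\Omega$, over a Hilbert space with orthonormal basis
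$\{\eta_j,\eta'_j\mid j\in\Gamma\}$. Let $\ell_j,\ell'_j$ be the corresponding left
creation operators and $r_j,r'_j$ the right ones. For $\Gamma=\mathbb N$, the
operators $c_k=\ell_k+\ell_k'^*$ form a free circular system. Let $\cl C$ be the
unital $C^*$-algebra and $N$ the von Neumann algebra that they generate. The vacuum
state $\tau$ is a faithful trace on $N$. On $M_d(N)$ we write $\EE=\id\otimes\tau$
and $\tr=\Tr\otimes\tau$, and $L_p$-norms refer to $\tr$. Let
\[
P\colon\cl C\to R[\theta],\qquad Px=\sum\tau(c_k^*x)e_k,\qquad\kappa=\|P\|_{cb}.
\]
By \eqref{norm}, trace duality and Kaplansky's density theorem,
\begin{equation}\label{dual}
\kappa=\sup\Big\|\sum s^{\theta/2}b_kt^{(1-\theta)/2}\otimes c_k\Big\|_1.
\end{equation}
The supremum runs over all $d$, all densities $s,t\in M_d$ and all finite sequences
$(b_k)$ in $M_d$ with $\sum\|b_k\|_2^2\le1$. By continuity we may allow singular
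$s,t$. H\"older's inequality gives $0<\kappa\le1$.

\begin{pro}\label{extremal}
Parts {\rm(i)} and {\rm(ii)} of Theorem \ref{main} hold with $1/\kappa$ in place of
$K(\theta)$.
\end{pro}

We need an extension of the Sublemma of \cite{P4} to tensors that have matrix
coefficients and are not linear in the generators. Its proof follows that paper. Let
$\lambda_j>0$ for $j\in\Gamma$, and let $\cl L$ be the von Neumann algebra generated
by the generalized circular elements
\[
x_j=\lambda_j^{\theta/2}\ell_j+\lambda_j^{(\theta-1)/2}\ell_j'^*.
\]
For an operator $X$ on the Fock space put
$\omega_j(X)=\lambda_j^{-\theta/2}\langle X\Omega,\eta_j\rangle$. The commutators
$[r_j^*,\ell_j]$ and $[\ell_j'^*,r_j']$ both equal the projection onto
$\mathbb C\Omega$. It follows that
$\lambda_j^{(1-\theta)/2}r'_j+\lambda_j^{-\theta/2}r_j^*$ commutes with every $x_i$
and $x_i^*$. Evaluating its commutator with $X$ in the vacuum state, we get
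\begin{equation}\label{kms}
\forall X\in\cl L\qquad
\omega_j(X)=\lambda_j^{(1-\theta)/2}\langle X\eta'_j,\Omega\rangle.
\end{equation}

\begin{slem}
Let $u\colon A\to R[\theta]$ be a complete contraction on a $C^*$-algebra, with
coordinates $u_m\in A^*$. For every $T\in M_d(A\otimes_{\min}\cl L)$ and all
densities $s,t\in M_d$,
\[
\sum_{j,m}\big\|s^{\theta/2}\,(\id\otimes u_m\otimes\omega_j)(T)\,
t^{(1-\theta)/2}\big\|_2^2\le\|T\|^2.
\]
\end{slem}

\begin{proof}
We use two known facts. By \cite{PS}, there is a $*$-homomorphism $\chi$ from a
$C^*$-algebra $B$ with the WEP onto $\cl L$. By \cite[Lemma 2]{P4}, every
$C^*$-algebra $B'$ with the WEP satisfies, isometrically,
\begin{equation}\label{wep}
B'\otimes_{\min}(C_n,R_n)_\theta=(B'\otimes_{\min}C_n,B'\otimes_{\min}R_n)_\theta.
\end{equation}

Assume $\|T\|<1$. It suffices to bound the sum over $m\le n$ and $j$ in a finite set.
The map $\id\otimes\chi$ is a $*$-homomorphism from $M_d(A\otimes_{\min}B)$ onto
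$M_d(A\otimes_{\min}\cl L)$, so $T$ has a lifting $\widetilde T$ of norm less than
$1$. Let $B'=M_d(B)$. Since $\|u\|_{cb}\le1$, the $n$-tuple
$((\id\otimes u_m\otimes\id)\widetilde T)_{m\le n}$ lies in the unit ball of the
space \eqref{wep}.

For $0\le{\rm Re}\,\zeta\le1$ and $S_1,\dots,S_n\in B'$ put
\[
W_\zeta(S)=\Big(\lambda_j^{(\theta-\zeta)/2}\,s^{\zeta/2}\,
(\id\otimes\omega_j\chi)(S_m)\,t^{(1-\zeta)/2}\Big)_{j,m},
\]
and measure this in the $\ell_2$-sum of the Hilbert--Schmidt norms. The family
$W_\zeta$ is bounded and analytic. Let $\varphi$ be the vacuum state on $\cl L$. If
${\rm Re}\,\zeta=0$, Bessel's inequality for $(\eta_j)$ gives
\[
\|W_\zeta(S)\|^2\le\Tr\Big(t\,(\id\otimes\varphi\chi)\Big(\sum S_m^*S_m\Big)\Big)
\le\Big\|\sum S_m^*S_m\Big\|.
\]
If ${\rm Re}\,\zeta=1$, then \eqref{kms} and Bessel's inequality for $(\eta'_j)$ give
in the same way $\|W_\zeta(S)\|^2\le\|\sum S_mS_m^*\|$. By the three lines lemma,
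$W_\theta$ is contractive on the space \eqref{wep}. Applying it to our $n$-tuple
proves the assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{extremal}]
Suppose that $P$ satisfies \eqref{fact} with some constant $K$. The triangle
inequality shows that $\|\sum_1^nc_k^*c_k\|$ and $\|\sum_1^nc_kc_k^*\|$ are at most
$(\sqrt n+1)^2$. Hence, by H\"older's inequality,
\begin{equation}\label{test}
n=\sum\nolimits_1^n\|Pc_k\|^2\le K^2(\sqrt n+1)^2
\end{equation}
for all $n$. Thus $K\ge1$, and $u=P/\kappa$ satisfies (ii).

We turn to (i). We may assume that $A$ is unital, since we can pass to $u^{**}$ on
$A^{**}$ and then majorize the restrictions of the states by states of $A$. We shall
prove that, for finitely many $a_i\in A$ and $\lambda_i>0$,
\begin{equation}\label{seq}
\kappa^2\sum\|ua_i\|^2\le\Big\|\sum\lambda_i^\theta a_i^*a_i\Big\|^{1-\theta}
\Big\|\sum\lambda_i^{\theta-1}a_ia_i^*\Big\|^\theta.
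\end{equation}
This suffices, as in \cite{P4}. Indeed, the functions
\[
(f_0,f_1)\mapsto\sum_i\big[(1-\theta)\lambda_i^\theta f_0(a_i^*a_i)
+\theta\lambda_i^{\theta-1}f_1(a_ia_i^*)-\kappa^2\|ua_i\|^2\big]
\]
form a convex cone of continuous affine functions on the compact convex set of pairs
of states. By \eqref{seq} and the arithmetic-geometric mean inequality, each has a
non-negative maximum. By Hahn--Banach they are all non-negative at one pair
$(f_0,f_1)$. Taking a single term and minimizing over $\lambda$ gives \eqref{fact}
with $K=1/\kappa$.

Multiplying all the $\lambda_i$ by one number does not change the right side of
\eqref{seq}, so we may make the two norms equal. By homogeneity it is then enough to
prove $\kappa^2\sum\|ua_i\|^2\le1$ when both norms are less than $1$. In that case
\[
U=1-\sum\lambda_i^\theta a_i^*a_i\quad\text{and}\quad
V=1-\sum\lambda_i^{\theta-1}a_ia_i^*
\]
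are positive and invertible. For small $\vp>0$, the elements
$U'=(U-\vp V)/(1-\vp^2)$ and $V'=(V-\vp U)/(1-\vp^2)$ are positive. They satisfy
$U'+\vp V'=U$ and $\vp U'+V'=V$. Add to our family the element
$(\vp^\theta U')^{1/2}$ with weight $\lambda=1/\vp$, and the element
$(\vp^{1-\theta}V')^{1/2}$ with weight $\lambda=\vp$. This can only increase
$\sum\|ua_i\|^2$, and now
\begin{equation}\label{ds}
\sum\lambda_i^\theta a_i^*a_i=\sum\lambda_i^{\theta-1}a_ia_i^*=1.
\end{equation}

Let $\Gamma$ be the set of pairs $(i,k)$ with $k\in\mathbb N$, and put
$\lambda_{ik}=\lambda_i$. By \eqref{ds}, the operators
\[
L_k=\sum_i\lambda_i^{\theta/2}a_i\otimes\ell_{ik},\qquad
L'_k=\sum_i\lambda_i^{(\theta-1)/2}a_i^*\otimes\ell'_{ik}\qquad(k\in\mathbb N)
\]
are isometries with mutually orthogonal ranges. The $\ell_k,\ell'_k$ generate the
Cuntz algebra $\cl O_\infty$, which is universal for such families \cite{Cu}. So
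there is a unital $*$-homomorphism $\sigma$ on $\cl O_\infty$ with
$\sigma(\ell_k)=L_k$ and $\sigma(\ell'_k)=L'_k$. Since
$\sigma(c_k)=\sum_ia_i\otimes x_{ik}$, it maps $\cl C$ into $A\otimes_{\min}\cl L$.
Moreover,
\[
\forall w\in\cl O_\infty\qquad
(\id\otimes\omega_{ik})(\sigma(w))=\langle w\Omega,\eta_k\rangle\,a_i.
\]
It is enough to check this when $w$ is a product of creation operators followed by a
product of annihilation operators. Then both sides equal $a_i$ if $w=\ell_k$, and
both vanish otherwise. Note that $\langle w\Omega,\eta_k\rangle=\tau(c_k^*w)$ for
$w\in\cl C$.

Let $Y$ be in the unit ball of $M_d(\cl C)$, and write
$(\id\otimes P)Y=\sum y_k\otimes e_k$. For $T=(\id\otimes\sigma)Y$ we obtain
$(\id\otimes u_m\otimes\omega_{ik})(T)=u_m(a_i)y_k$. The Sublemma therefore gives
\[
\sum_i\|ua_i\|^2\ \sum_k\|s^{\theta/2}y_kt^{(1-\theta)/2}\|_2^2\le1.
\]
Taking the supremum over $d,Y,s,t$ yields $\kappa^2\sum\|ua_i\|^2\le1$.
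\end{proof}

To compute $\kappa$ we need a formula for the $L_1$-norm in \eqref{dual}. Equations
\eqref{dyson} below are the standard Dyson equations of free probability (cf.\
\cite{Le}). Expressing a log-determinant through their solution is also a known
method. See \cite{HLN} for random matrices with a variance profile, and \cite{MS,Ka}
for variational formulas for determinants of matrix-valued semicircular elements. We
prove the version we need.

\begin{lem}\label{det}
Let $(z_k)$ be a finite sequence in $M_d$ and $Z=\sum z_k\otimes c_k$. For
$r>-\|Z\|^{-2}$, the matrices $G_r=\EE[(1+rZ^*Z)^{-1}]$ and
$H_r=\EE[(1+rZZ^*)^{-1}]$ satisfy
\begin{equation}\label{dyson}
G_r^{-1}=1+r\sum z_k^*H_rz_k,\qquad H_r^{-1}=1+r\sum z_kG_rz_k^*.
\end{equation}
For $r\ge0$ we have
\begin{equation}\label{var}
\tr\log(1+rZ^*Z)=\min_{G,H>0}\Big\{\Tr\psi(G)+\Tr\psi(H)
+r\sum\Tr(Hz_kGz_k^*)\Big\},
\end{equation}
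and $(G_r,H_r)$ is the only minimizer.
\end{lem}

\begin{proof}
The $*$-moments of $(c_k)$ count the non-crossing pairings in which every pair joins
some $c_k$ to $c_k^*$. Sorting by the partner of the first letter gives
\[
\EE[(Z^*Z)^m]=\sum_{i+j=m-1}\sum_kz_k^*\,\EE[(ZZ^*)^i]\,z_k\,\EE[(Z^*Z)^j]
\qquad(m\ge1).
\]
Hence $G_r=1-r\sum z_k^*H_rz_kG_r$ for small $|r|$. By analyticity this holds for all
$r>-\|Z\|^{-2}$. The equation for $H_r$ is proved in the same way.

Let $r\ge0$, and let $\Phi_r(G,H)$ be the expression in braces. Equations
\eqref{dyson} say that $(G_r,H_r)$ is a critical point of $\Phi_r$. Any other pair is
reached at $x=1$ along a path
\[
x\mapsto\big(G_r^{1/2}e^{xU}G_r^{1/2},\ H_r^{1/2}e^{xV}H_r^{1/2}\big),
\]
where $U,V$ are Hermitian and not both zero. Along this path $\Tr\log G$ and
$\Tr\log H$ are affine in $x$. By diagonalizing $U$ and $V$, we see that the other
non-constant terms of $\Phi_r$ are sums of real exponentials with non-negative
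coefficients, and that $\Tr G+\Tr H$ is strictly convex. So $\Phi_r$ is strictly
convex along the path, and $(G_r,H_r)$ is its only minimizer.

Finally, since $(G_r,H_r)$ is critical, for $r>0$ we have
\[
\frac d{dr}\Phi_r(G_r,H_r)=\sum\Tr(z_k^*H_rz_kG_r)=\frac{\Tr(1-G_r)}r
=\frac d{dr}\tr\log(1+rZ^*Z).
\]
Both functions vanish at $r=0$, so \eqref{var} follows.
\end{proof}

\begin{pro}\label{value}
We have $\kappa=1/K(\theta)$.
\end{pro}

\begin{proof}
Let $Z$ be one of the sums in \eqref{dual}. By \eqref{int},
\begin{equation}\label{L1}
\pi\|Z\|_1=\int_0^\infty\tr\log(1+y^{-2}Z^*Z)\,dy.
\end{equation}
After multiplying $Z$ by unitary matrices, we may assume that $s$ and $t$ are
diagonal, with entries $s_i$ and $t_j$. Put $w_{ij}=\sum_k|b_k(i,j)|^2$, so that
$\sum w_{ij}\le1$. Given $g,h\in\cl G$, use \eqref{var} with $r=y^{-2}$ and the test
matrices $G={\rm diag}(g(y/t_j))$ and $H={\rm diag}(h(y/s_i))$. Integrating in $y$,
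and using $\sum s_i=\sum t_j=1$, we find
\[
\pi\|Z\|_1\le\Psi(g)+\Psi(h)+\sum_{i,j}w_{ij}(s_i/t_j)^\theta D_{s_i/t_j}(g,h)
\le\sup_\rho J_\rho(g,h).
\]
Thus $\kappa\le1/K(\theta)$.

For the converse, note that $D_\rho(g,h)$ is non-increasing in $\rho$, while
\begin{equation}\label{sym}
\rho D_\rho(g,h)=D_{1/\rho}(h,g)
\end{equation}
is non-decreasing. In particular, if $J_\rho(g,h)$ is finite for one $\rho$, it is
finite for all $\rho$. Fix a rational number $q>1$ and an integer $L\ge1$.

\begin{clm}
For every probability vector $(\mu_l)_{|l|\le L}$,
\[
\inf_{g,h\in\cl G}\sum_l\mu_lJ_{q^l}(g,h)\le\pi\kappa.
\]
\end{clm}

Put $\mu_l=0$ for $|l|>L$. Let $m>L$, and choose positive integers $d_1,\dots,d_m$
such that $d_iq^i$ does not depend on $i$. Divide the matrices of size $d=\sum d_i$
into blocks of these sizes. Let $s=t$ be the density that equals the scalar
$t_i=(md_i)^{-1}$ on the $i$-th block. Then $t_i/t_j=q^{i-j}$. For $(b_k)$ take all
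the matrix units, multiplying those in block $(i,j)$ by
$(\mu_{i-j}/(md_id_j))^{1/2}$. Then $\sum\|b_k\|_2^2\le1$. For
$z_k=s^{\theta/2}b_kt^{(1-\theta)/2}$ we have
\[
\sum_k\Tr(Hz_kGz_k^*)=\frac1m\sum_{i,j}\mu_{i-j}\,t_i^\theta t_j^{1-\theta}\,
\frac{\Tr H_{ii}}{d_i}\,\frac{\Tr G_{jj}}{d_j},
\]
where $H_{ii}$ and $G_{jj}$ are the diagonal blocks.

The functional in \eqref{var} is therefore invariant under conjugation by block
diagonal unitaries. By uniqueness, $G_r$ and $H_r$ are block diagonal with scalar
blocks. For $r=y^{-2}$, write these scalars as $g_j(y/t_j)$ and $h_i(y/t_i)$. The
definition of $G_r$ and $H_r$ shows that $g_j,h_i\in\cl G$. Let
$I_l=\{j\mid1\le j\le m,\ 1\le j+l\le m\}$. Then \eqref{dual}, \eqref{var} and
\eqref{L1} give
\begin{equation}\label{avg}
\frac1m\sum_{j=1}^m\big(\Psi(g_j)+\Psi(h_j)\big)
+\sum_l\mu_lq^{l\theta}\,\frac1m\sum_{j\in I_l}D_{q^l}(g_j,h_{j+l})\le\pi\kappa.
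\end{equation}

Set $a=m/(m-L)$, $g=(g_1\cdots g_m)^{a/m}$ and $h=(h_1\cdots h_m)^{a/m}$. The
function $\psi(e^{-v})=e^{-v}-1+v$ is convex in $v$. Also
$\psi(e^{-av})\le a^2\psi(e^{-v})$ for $v\ge0$, because
$\psi(e^{-v})=v^2\int_0^1(1-x)e^{-vx}dx$. Hence
$\Psi(g)\le a^2m^{-1}\sum\Psi(g_j)$, and likewise for $h$. Since all our functions
are at most $1$, and $|I_l|\ge m-L$ for $|l|\le L$, we also have
\[
g(y)h(y/q^l)\le\prod_{j\in I_l}\big(g_j(y)h_{j+l}(y/q^l)\big)^{1/|I_l|}
\le\frac am\sum_{j\in I_l}g_j(y)h_{j+l}(y/q^l).
\]
So \eqref{avg} implies $\sum\mu_lJ_{q^l}(g,h)\le a^2\pi\kappa$. Letting $m\to\infty$
proves the Claim.

Now let $\cl V$ be the set of real vectors $(v_l)_{|l|\le L}$ for which some
$g,h\in\cl G$ satisfy $J_{q^l}(g,h)\le v_l$ for all $l$. It is non-empty by the
Claim. It is convex, as one sees by taking weighted geometric means of the functions.
For $\vp>0$, it must meet the open convex set $\{v\mid\max v_l<\pi\kappa+\vp\}$.
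Otherwise a separating functional, suitably normalized, would be a probability vector
contradicting the Claim. So some pair satisfies $J_{q^l}(g,h)\le\pi\kappa+\vp$ for
all $|l|\le L$. As $D_\rho$ is non-increasing in $\rho$, this pair satisfies
\[
J_\rho(g,h)\le q\,(\pi\kappa+\vp)\qquad(q^{-L}\le\rho\le q^L).
\]

Take a sequence of such pairs with $q\to1$, $q^L\to\infty$ and $\vp\to0$. By Helly's
selection theorem, a subsequence converges pointwise to non-decreasing functions
$g,h$ with values in $[0,1]$. With the convention $\psi(0)=\infty$, Fatou's lemma
gives $J_\rho(g,h)\le\pi\kappa$ for every $\rho>0$. In particular $\Psi(g)$ and
$\Psi(h)$ are finite, so $g$ and $h$ never vanish and belong to $\cl G$. Therefore
$1/K(\theta)\le\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Parts (i) and (ii) follow from Propositions \ref{extremal} and \ref{value}. We prove
(iii). The symmetry $K(\theta)=K(1-\theta)$ follows from \eqref{sym}. Since $|c_1|$
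has the quarter-circle law, the case $d=1$ of \eqref{dual} gives
\[
\kappa\ge\|c_1\|_1=\frac1\pi\int_0^2x\sqrt{4-x^2}\,dx=\frac8{3\pi}.
\]

Let $\theta=1/2$ and $g(y)=\tau((1+y^{-2}c_1^*c_1)^{-1})$. By Lemma \ref{det} and
\eqref{L1}, we have $J_1(g,g)=\pi\|c_1\|_1=8/3$. The Cauchy--Schwarz inequality gives
$\rho^{1/2}D_\rho(g,g)\le D_1(g,g)$. Hence $\sup_\rho J_\rho(g,g)=8/3$, and
$K(1/2)=3\pi/8$.

For general $\theta$, let $X$ be an $m\times n$ matrix whose entries are distinct
members of $(c_k)$. Then $\|X\|_2^2=mn$ and $\|X\|_4^4=mn(m+n)$. By H\"older's
inequality,
\[
\|X\|_1\ge\|X\|_2^3\,\|X\|_4^{-2}=mn(m+n)^{-1/2}.
\]
In \eqref{dual}, take for $s$ and $t$ the normalized coordinate projections of ranks
$m$ and $n$, and for $(b_k)$ the $mn$ matrix units divided by $\sqrt{mn}$. We get
$\kappa^2\ge m^{1-\theta}n^\theta/(m+n)$. Letting $n/(m+n)\to\theta$ gives
$K(\theta)\le c(\theta)^{1/2}$.

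Finally, take $h(y)=\min\{1,(\theta y)^\theta\}$ and
$g(y)=(1+\theta^\theta y^{\theta-2})^{-1}$. Then $\Psi(h)=\theta/(1+\theta)$ and
$\rho^\theta h(y/\rho)\le(\theta y)^\theta$, while
\[
\psi(g(y))+\theta^\theta y^{\theta-2}g(y)=\log(1+\theta^\theta y^{\theta-2}).
\]
Using \eqref{int}, we arrive at
\[
c(\theta)^{-1/2}\le\frac1{K(\theta)}
\le\frac{\theta^{\theta/(2-\theta)}}{\sin(\pi/(2-\theta))}
+\frac\theta{\pi(1+\theta)}.
\]
Both bounds equal $1-\frac\theta2\log\frac1\theta+O(\theta)$ as $\theta\to0$.
\end{proof}

It is observed in \cite{P4} that the constant $c(\theta)$ remains valid for complete
contractions defined only on a subspace $E\subset A$ with exactness constant $1$.
Inequality \eqref{fact} is then asserted for $a\in E$. Our proof applies $u$ to
products of the $a_i$ and their adjoints, so it does not cover this situation. In
fact no improvement is possible there.

\begin{thm}\label{exact}
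Let $E=\overline{\rm span}[c_k]\subset\cl C$. Then $E$ has exactness constant $1$,
and $u=c(\theta)P_{|E}\colon E\to R[\theta]$ is a complete contraction that does not
satisfy \eqref{fact} on $E$ for any $K<c(\theta)$.
\end{thm}

\begin{proof}
The space $E$ lies in the nuclear $C^*$-algebra $\cl O_\infty$, so its exactness
constant is $1$. The last assertion follows from \eqref{test}. It remains to estimate
$\|P_{|E}\|_{cb}$.

Let $Z=\sum z_k\otimes c_k$ be a finite sum with $z_k\in M_d$ and $\|Z\|<1$. Put
$G=G_{-1}\ge1$, $H=H_{-1}\ge1$ and $v_k=H^{1/2}z_kG^{1/2}$. Then \eqref{dyson} reads
\[
\sum v_k^*v_k=G-1,\qquad\sum v_kv_k^*=H-1.
\]
For $\vp>0$ let $w_k(\zeta)=(H-1+\vp)^{-\zeta/2}\,v_k\,(G-1+\vp)^{(\zeta-1)/2}$. The
sequence $(w_k(\zeta))$ lies in the unit ball of $M_d(C)$ when ${\rm Re}\,\zeta=0$,
and in that of $M_d(R)$ when ${\rm Re}\,\zeta=1$. So $(w_k(\theta))$ lies in the unit
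ball of $M_d(R[\theta])$. Expressing $z_k$ through $w_k(\theta)$ and letting
$\vp\to0$, we find
\[
\Big\|\sum z_k\otimes e_k\Big\|_{M_d(R[\theta])}
\le\|H^{-1}(H-1)^\theta\|^{1/2}\,\|G^{-1}(G-1)^{1-\theta}\|^{1/2}.
\]
Both $x^\theta/(1+x)$ and $x^{1-\theta}/(1+x)$ have maximum $1/c(\theta)$ on
$[0,\infty)$. Hence $\|P_{|E}\|_{cb}\le1/c(\theta)$.
\end{proof}

\setcounter{thm}{0}
\renewcommand{\thethm}{A\arabic{thm}}

\section*{Appendix}

We now apply Lemma \ref{det} to the embedding problem. Non-commutative $L_p$-spaces
carry their natural operator space structure, for which $L_1(M)$ is the predual of
$M^{\rm op}$. We write $p'$ for the conjugate exponent, and $S_p^d[E]$ for the vector
valued Schatten class of \cite{P2}.

\begin{thm}\label{embed}
Let $1\le p\le2$ and $0<\theta<1$. The space $R[\theta]$ embeds completely
isometrically into $L_p(M)$, for some von Neumann algebra $M$, if and only if
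$1/p'\le\theta\le1/p$. In particular $OH$, and indeed every $R[\theta]$, embeds
completely isometrically into the predual of a von Neumann algebra.
\end{thm}

The proof uses the following known facts.
\begin{itemize}
\item[(a)] (\cite{P2}; see also \cite[\S1]{X1}.) We have
$S_p^d[L_p(M)]=L_p(M_d\otimes M)$. For the entrywise pairing,
$S_p^d[E]^*=S_{p'}^d[E^*]$. For $y\in M_d(E)$,
\[
\|y\|_{M_d(E)}=\sup\{\|ayb\|_{S_p^d[E]}\mid\|a\|_{2p}\le1,\ \|b\|_{2p}\le1\}.
\]
So a map that preserves the norms of $S_p^d[\,\cdot\,]$ for all $d$ is a complete
isometry.
\item[(b)] (\cite[Lemma 3.2]{X1}.) Let $1/p'<\theta<1/p$, and put
$\alpha=1/p-\theta$ and $\beta=\theta-1/p'$. For $x_k\in M_d$,
\[
\Big\|\sum x_k\otimes e_k\Big\|^2_{S_{p'}^d[R[1-\theta]]}
=\sup_{s,t}\sum\|s^{\alpha/2}x_kt^{\beta/2}\|_2^2,
\]
where $s,t$ run over the densities. For $p=1$ this is just \eqref{norm}. Recall also
that $R[\theta]^*=R[1-\theta]$.
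\item[(c)] (\cite{Ra}.) For a von Neumann algebra $\cl N$ and an ultrafilter $\cl U$,
the ultrapower $L_p(\cl N)_{\cl U}$ is isometric to $L_p(M)$, where $M$ is the von
Neumann algebra $((\cl N_*)_{\cl U})^*$. The identification respects the left and
right module actions. Applied to $M_d\otimes\cl N$, it therefore gives
$L_p(M_d\otimes\cl N)_{\cl U}=L_p(M_d\otimes M)$ entry by entry.
\end{itemize}

Fix $p,\theta,\alpha,\beta$ as in (b). Then $p<2$, $\alpha,\beta>0$ and
$1+\alpha+\beta=2/p$. For a finite sequence $z=(z_k)$ in $M_d$ put
\[
Q(U,V)=\sum\Tr(Uz_kVz_k^*),\qquad
|||z|||=\inf_{s,t}Q(s^{-\alpha},t^{-\beta})^{1/2},
\]
where $s,t$ run over the densities. Relabel the circular system as
$(c_{ijk})_{i,j,k\ge1}$, and define
\[
\xi_k^m=\sum_{i,j=1}^mi^{-(1+\alpha)/2}\,j^{-(1+\beta)/2}\,e_{ij}\otimes c_{ijk}
\in M_m(N).
\]
Because these weights are products, the minimum in \eqref{var} reduces to one over
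two $d\times d$ matrices. Because they are powers, it has approximately the same
form at every scale between $1/m$ and $1$.

\begin{pro}\label{limit}
There is a constant $\gamma>0$, depending only on $p$ and $\theta$, such that for
every $d$ and every finite sequence $z$ in $M_d$,
\[
\lim_{m\to\infty}(\log m)^{-1/p}\Big\|\sum z_k\otimes\xi_k^m\Big\|_p
=\gamma\,|||z|||.
\]
\end{pro}

\begin{proof}
Let $Z_m=\sum z_k\otimes\xi_k^m$, and let
$\Delta_m(\delta)=\tr\log(1+\delta^{-2/p}Z_m^*Z_m)$ for $\delta>0$. By \eqref{int},
\begin{equation}\label{Lp}
\int_0^\infty\Delta_m(\delta)\,d\delta=\frac\pi{\sin(\pi p/2)}\,\|Z_m\|_p^p.
\end{equation}

\emph{Step 1: reduction to two matrices.} Apply Lemma \ref{det} in $M_d\otimes M_m$.
The last term of \eqref{var} involves only the diagonal blocks $H_i,G_j\in M_d$ of
$H$ and $G$. So the functional is invariant under conjugation by $1\otimes w$, for
every diagonal unitary $w\in M_m$. Its unique minimizer is therefore block diagonal.
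Since $\delta^{1-2/p}=\delta^{-\alpha-\beta}$, we obtain
\begin{equation}\label{blocks}
\delta\Delta_m(\delta)=\min_{H_i,G_j>0}\Big\{\delta\sum_{i=1}^m\Tr\psi(H_i)
+\delta\sum_{j=1}^m\Tr\psi(G_j)+Q(U,V)\Big\},
\end{equation}
where $U=\delta\sum_i(i\delta)^{-1-\alpha}H_i$ and
$V=\delta\sum_j(j\delta)^{-1-\beta}G_j$. For $a>0$ put
\[
F^\alpha_{\delta,m}(a)=\inf\Big\{\delta\sum_{i=1}^m\psi(h_i)\ \Big|\ h_i>0,\
\delta\sum_{i=1}^m(i\delta)^{-1-\alpha}h_i\le a\Big\}.
\]
This function is finite, non-negative and non-increasing. We claim that
\begin{equation}\label{two}
\delta\Delta_m(\delta)=\inf_{U,V>0}\big\{\Tr F^\alpha_{\delta,m}(U)
+\Tr F^\beta_{\delta,m}(V)+Q(U,V)\big\}.
\end{equation}
Given $(H_i)$ as in \eqref{blocks}, let $(v_l)$ be an orthonormal eigenbasis of $U$.
Since $\psi$ is convex, $\Tr\psi(H_i)\ge\sum_l\psi(\langle H_iv_l,v_l\rangle)$. Hence
$\delta\sum\Tr\psi(H_i)\ge\Tr F^\alpha_{\delta,m}(U)$. The same applies to $(G_j)$,
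which proves ``$\ge$'' in \eqref{two}. Conversely, given $U$ and $V$, choose the
$H_i$ diagonal in an eigenbasis of $U$, with entries that nearly attain
$F^\alpha_{\delta,m}$ at each eigenvalue. Choose the $G_j$ likewise. Since $Q$ is
non-decreasing in each positive argument, this proves ``$\le$''.

\emph{Step 2: the limit as $\delta\to0$ and $m\delta\to\infty$.} All limits in this
step are taken in this sense. For $\lambda,x>0$, the function
$h\mapsto\psi(h)+\lambda x^{-1-\alpha}h$ is minimal at
$h_\lambda(x)=(1+\lambda x^{-1-\alpha})^{-1}$. Consequently
\[
F^\alpha_{\delta,m}\Big(\delta\sum_{i=1}^m\frac1{(i\delta)^{1+\alpha}+\lambda}\Big)
=\delta\sum_{i=1}^m\psi(h_\lambda(i\delta)).
\]
Both sums are Riemann sums of positive, decreasing, integrable functions on
$(0,\infty)$, so they converge to the corresponding integrals. By scaling, these
integrals are positive multiples of $\lambda^{-\alpha/(1+\alpha)}$ and
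$\lambda^{1/(1+\alpha)}$ respectively. As $\lambda$ is arbitrary and
$F^\alpha_{\delta,m}$ is monotone, there is a constant $k_\alpha>0$ such that
\[
\forall a>0\qquad F^\alpha_{\delta,m}(a)\to k_\alpha a^{-1/\alpha}.
\]
The limit is continuous, and decreases from $\infty$ to $0$. By monotonicity again,
$\min\{F^\alpha_{\delta,m},T\}$ converges uniformly on $(0,\infty)$ for each $T>0$.
The same holds for $\beta$. Put
\[
\Lambda=\inf_{U,V>0}\big\{k_\alpha\Tr U^{-1/\alpha}+k_\beta\Tr V^{-1/\beta}
+Q(U,V)\big\}.
\]
The terms in \eqref{two} are non-negative, so truncating $F^\alpha_{\delta,m}$ and
$F^\beta_{\delta,m}$ at $T$ does not affect the minimum of that infimum and $T$.
Hence $\min\{\delta\Delta_m(\delta),T\}\to\min\{\Lambda,T\}$. Choosing $T>\Lambda$
shows that $\delta\Delta_m(\delta)\to\Lambda$.

To compute $\Lambda$, write $U=(as)^{-\alpha}$ and $V=(bt)^{-\beta}$, with $a,b>0$
and densities $s,t$. The expression to be minimized becomes
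\[
k_\alpha a+k_\beta b+a^{-\alpha}b^{-\beta}Q(s^{-\alpha},t^{-\beta}).
\]
Rescale $a$ and $b$ by $Q(s^{-\alpha},t^{-\beta})^{p/2}$. Since
$1+\alpha+\beta=2/p$, we get
\[
\Lambda=k\,|||z|||^p,\qquad
k=\inf_{a,b>0}\{k_\alpha a+k_\beta b+a^{-\alpha}b^{-\beta}\}>0.
\]

\emph{Step 3: integration in $\delta$.} Let $\vp>0$. By Step 2, there is $L>1$ such
that
\[
|\delta\Delta_m(\delta)-\Lambda|\le\vp\qquad(L/m\le\delta\le1/L).
\]
Let $m>L^2$. The integral of $\Delta_m$ over this interval lies between
$(\Lambda-\vp)\log(m/L^2)$ and $(\Lambda+\vp)\log(m/L^2)$.

The other two ranges contribute an amount bounded in $m$. For $\delta>1/L$, we have
$\Delta_m(\delta)\le\delta^{-2/p}\|Z_m\|_2^2$. Here $2/p>1$, and
$\sup_m\|Z_m\|_2<\infty$ because $\alpha,\beta>0$. For $\delta<\delta_0=L/m$, since
$\tr1=dm$, we have
\[
\Delta_m(\delta)\le\Delta_m(\delta_0)+\frac{2dm}p\log\frac{\delta_0}\delta.
\]
The integral of the right side over $(0,\delta_0)$ is at most $\Lambda+\vp+2dL$.

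Thus $(\log m)^{-1}\int_0^\infty\Delta_m(\delta)\,d\delta\to\Lambda$. By \eqref{Lp},
the proposition holds with $\gamma^p=k\sin(\pi p/2)/\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
Suppose first that $1/p'<\theta<1/p$. By Proposition \ref{limit}, $|||\cdot|||$ is a
pointwise limit of norms on $(M_d)^n$. It dominates $(\sum\|z_k\|_2^2)^{1/2}$, so it
is a norm. Its open unit ball consists of the sequences
$(s^{\alpha/2}b_kt^{\beta/2})$, with densities $s,t$ and $\sum\|b_k\|_2^2<1$. Its
dual norm for the entrywise pairing is therefore the norm described in (b). By the
duality in (a),
\[
|||z|||=\Big\|\sum z_k\otimes e_k\Big\|_{S_p^d[R[\theta]]}.
\]

Regard each $M_m(N)$ as a corner of $\cl N=B(\ell_2)\overline\otimes N$. Let $\cl U$
be a free ultrafilter on $\{2,3,\dots\}$, and let $M$ be given by (c). By Proposition
\ref{limit}, the sequence $(\gamma^{-1}(\log m)^{-1/p}\xi_k^m)_m$ is bounded in
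$L_p(\cl N)$. Let $\xi_k\in L_p(M)$ be its class. For every $d$ and every finite
sequence $z$ in $M_d$, the same proposition gives
\[
\Big\|\sum z_k\otimes\xi_k\Big\|_{L_p(M_d\otimes M)}=|||z|||
=\Big\|\sum z_k\otimes e_k\Big\|_{S_p^d[R[\theta]]}.
\]
By (a), $e_k\mapsto\xi_k$ extends to a complete isometry from $R[\theta]$ into
$L_p(M)$.

The endpoint cases are known: $R[1/p]$ and $R[1/p']$ are the column and row subspaces
of the Schatten class $S_p$ (see \cite[\S1]{X1}).

Conversely, let $e_k\mapsto\xi_k$ be any complete isometry of $R[\theta]$ into some
$L_p(M)$. Since $p/2\le1$, the reverse Minkowski inequality for positive operators
gives
\[
\Big\|\sum\nolimits_1^ne_{k1}\otimes\xi_k\Big\|_p^2
=\Big\|\sum\nolimits_1^n\xi_k^*\xi_k\Big\|_{p/2}\ge n.
\]
By \eqref{norm}, $y=\sum_1^ne_{k1}\otimes e_k$ has norm $n^{(1-\theta)/2}$ in
$M_n(R[\theta])$. Using (a) with $a=n^{-1/(2p)}1$ and $b=e_{11}$, we see that the
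left side above is at most $n^{1/p+1-\theta}$. Hence $\theta\le1/p$. The same
argument with rows gives $\theta\ge1/p'$.
\end{proof}

\begin{rk}
For $1/p'<\theta<1/p$, the algebra $M$ cannot be semifinite \cite{P5,P4,X1}, although
each $\xi_k^m$ lies in a finite algebra. There is no conflict, since the limit in
Proposition \ref{limit} is taken for a fixed sequence $z$. We do not know whether $M$
can be chosen hyperfinite, as it can for the completely isomorphic embeddings of
\cite{HM1}.
\end{rk}

\end{document}
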